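# Complete Minors via Connected Dominating Sets

Claude

*Autonomous unpublished manuscript*

**Abstract.** A theorem of Böhme, Kawarabayashi, Maharry and Mohar states that connectivity linear in $t$ forces a $K_t$ minor in every sufficiently large graph. Its proof uses the graph minor structure theorem and gives no reasonable bound on how large the graph must be. Norin and Postle asked for which $\beta>0$ connectivity $\Omega(t(\log t)^\beta)$ brings this bound down to $t(\log t)^{O(1)}$, and showed that every $\beta>1/4$ does.

We settle the question in optimal form. There is an absolute constant $C$ such that every $Ct$-connected graph with at least $Ct^2\log t$ edges has a $K_t$ minor. The branch sets are grown from disjoint connected sets, each of which dominates almost all of a part of the graph. The result has the following consequences:

- For $k\ge Ct$, a $k$-connected graph with no $K_t$ minor has $O(t^2\log t/k)$ vertices, matching the lower bound of Norin and Postle.
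- A $Ct$-connected graph containing $\log t$ disjoint $Ct$-connected subgraphs has a $K_t$ minor, answering a question of Norin, Postle and Song.
- Every $k$-connected graph with $m$ edges has a complete minor of order $\Omega(\min\{k,\sqrt{m/\log m}\})$.

## 1 Introduction

A graph has a *$K_t$ minor* if it contains $t$ disjoint connected vertex sets, called *branch sets*, with an edge between every two of them. Finding conditions that force such a minor is a central problem of structural graph theory, largely because of its role in graph colouring. Kostochka [13] and Thomason [21] proved that average degree of order $t\sqrt{\log t}$ suffices. Random graphs show that this order is needed even when average degree is replaced by connectivity.

These random graphs have few vertices. On the other hand, $K_{t-2,n}$ is arbitrarily large and $(t-2)$-connected, and it has no $K_t$ minor. Böhme, Kawarabayashi, Maharry and Mohar [1] showed that a constant factor more connectivity rules out all large examples.

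**Theorem** (Böhme et al. [1]). *For every $t$ there is $N(t)$ such that every $\lceil 31(t+1)/2\rceil$-connected graph with at least $N(t)$ vertices has a $K_t$ minor.*

The proof relies on the Robertson–Seymour structure theorem and does not give a reasonable value of $N(t)$. Norin and Postle obtained a nearly linear value under a stronger connectivity assumption.

**Theorem 1** (Norin and Postle [17]). *For all $\delta>0$ and $1/4<\beta\le 1/2$ there is $C$ such that every $Ct(\log t)^\beta$-connected graph with no $K_t$ minor has at most $t(\log t)^{3-5\beta+\delta}$ vertices.*

They also showed that the exponent cannot be smaller than $1-\beta$.

**Theorem 2** (Norin and Postle [17]). *There is $\varepsilon>0$ such that, for all large $t$ and all positive integers $k\le\varepsilon t\sqrt{\log t}$, some $k$-connected graph with no $K_t$ minor has at least $\varepsilon t^2\log t/k$ vertices.*

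Their paper closes by asking for which $\beta>0$ a bound of the form $t(\log t)^{O(1)}$ holds. Norin, Postle and Song [18, Question 6.1] asked a related question about linear connectivity: is there a constant $C$ such that every $Ct$-connected graph containing $(\log t)^C$ disjoint $Ct$-connected subgraphs has a $K_t$ minor?

#### Our contribution

Our main result answers both questions.

**Theorem 3.** *There is an absolute constant $C\ge2$ such that, for every $t\ge 2$, every $Ct$-connected graph with at least $Ct^2\log t$ edges has a $K_t$ minor.*

Both hypotheses are optimal up to the constant, the first by $K_{t-2,n}$ and the second by Theorem 2. A $k$-connected graph on $n$ vertices has at least $kn/2$ edges, so we obtain the following.

**Corollary 4.** *For $k\ge Ct$, every $k$-connected graph with no $K_t$ minor has fewer than $2Ct^2\log t/k$ vertices.*

Thus the question of Norin and Postle has a positive answer for every $\beta>0$, and also at connectivity $Ct$. The correct exponent is $1-\beta$ throughout the range $0\le\beta<1/2$.

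A $Ct$-connected subgraph has at least $C^2t^2/2$ edges, which answers the second question.

**Corollary 5.** *Every $Ct$-connected graph containing at least $\log t$ disjoint $Ct$-connected subgraphs has a $K_t$ minor.*

Choosing the largest admissible $t$ in Theorem 3 gives a bound for all graphs.

**Corollary 6.** *Every $k$-connected graph with $m\ge2$ edges has a complete minor of order $\Omega(\min\{k,\sqrt{m/\log m}\})$.*

The starting point is the method of Niklanovits, Simonov, Verma and Zeif [16] for Győri–Lovász partitions. They give the parts of the partition disjoint connected dominating sets (CDSs). A part that holds a CDS stays connected whichever vertices it receives, so the remaining vertices can be distributed freely. They use this freedom to meet size demands, and we use it to create edges between branch sets.

The method does not apply directly, because a $k$-connected graph may have only $O(1+k/\log n)$ disjoint CDSs [3]. We show that, at the cost of few edges, a graph can be cut into parts that each contain many disjoint *almost* dominating connected sets. Each part then yields a dense minor. The main technical step joins these minors while losing only a constant factor, both in connectivity and in the number of edges used.

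#### Related work

Delcourt and Postle [6] proved that a $K_t$-minor-free graph of sufficiently large linear density contains a highly connected subgraph on $O(t\log^3t)$ vertices. Lin [14] improved this to the optimal $O(t\log t)$. Corollary 4 shows that *every* $Ct$-connected subgraph is this small. Assembling a complete minor from smaller ones goes back at least to Norin, Postle and Song [18]. Serving fewer branch sets at deeper levels of a recursion is an idea from [6].

Cheriyan and Salavatipour [4] packed $\Omega(k/\log r)$ element-disjoint Steiner trees on $r$ terminals that are $k$-element-connected. That logarithmic loss is unavoidable, so our trees will reach only some of the terminals.

Several of our lemmas adapt known techniques. Lemma 14 is in the spirit of the sampling lemmas of Karger, Klein and Tarjan [9] and of Holm et al. [8]; for related work on vertex sampling, see [2, 5]. The slowly varying potential in Lemma 15 follows Komlós and Szemerédi [11], and Lemma 16 refines the random branch sets of [17, 21]. Lemma 19 uses moat growing from node-weighted Steiner problems [10, 12], and Lemma 20 uses exponential costs as in [19].

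**Paper organization.** Section 2 lists notation and the results we cite. Section 3 finds the almost dominating sets, and Section 4 turns them into dense minors. Section 5 builds the connections between the parts, and Section 6 proves Theorem 3. Section 7 states open problems. Two routine lemmas, marked ($\star$), are proved in the appendix.

## 2 Preliminaries

Graphs are finite and simple. We write $\log$ for the natural logarithm and $\lg$ for the binary one. The *volume* $\operatorname{vol}(X)$ of a vertex set is the sum of its degrees. A set $D$ *dominates* a vertex that lies in $D$ or has a neighbour in $D$. Two disjoint sets are *adjacent* if an edge joins them. For weights $a_v$, we write $a(X)=\sum_{v\in X}a_v$. The *scale* of a number $x\in(0,1]$ is $\lfloor\lg(1/x)\rfloor$. Throughout, $\theta=10^{-6}$.

Hypergraphs may have parallel edges, and we call their vertices *terminals*. A *cut* is a partition of the terminals into two nonempty sets. A hypergraph is *$k$-edge-connected* if at least $k$ edges meet both sides of each cut. A subhypergraph contains all terminals of its edges, and a single terminal counts as a connected subhypergraph.

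We use the following results, in which $C_0$ and $c_0$ are positive absolute constants.

**Theorem 7** (Mader [15]). *Every graph with $n\ge1$ vertices and at least $2kn$ edges has a $k$-connected subgraph.*

**Theorem 8** (Thomas and Wollan [20]). *In a $10k$-connected graph, any $k$ disjoint pairs of vertices can be joined by disjoint paths.*

**Theorem 9** (Delcourt and Postle [6]). *Let $k\ge t\ge3$. Every graph with $n\ge1$ vertices, at least $C_0kn$ edges and no $K_t$ minor has a $k$-connected subgraph on at most $C_0^2t\log^3t$ vertices.*

**Theorem 10** (Norin and Postle [17]). *For $t\ge3$, a bipartite graph with sides $A,B$ and no $K_t$ minor has at most $C_0t\sqrt{|A||B|\log t}+(t-2)(|A|+|B|)$ edges.*

**Theorem 11** (Censor-Hillel et al. [2]). *Let $H$ be a $k$-connected graph with $k\ge C_0\log|V(H)|$. If each vertex is kept independently with probability $1/2$, the kept vertices induce a $c_0k$-connected graph with probability at least $1-e^{-c_0k}$.*

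The next statement is the reduction lemma for element connectivity, applied until no edge between non-terminals remains.

**Theorem 12** (Hind and Oellermann [7]; see also [4]). *Let $U$ be an independent set in a graph, and suppose that no set of fewer than $k$ vertices outside $U$ separates two vertices of $U$. Then there are disjoint connected sets outside $U$ whose neighbourhoods in $U$ are the edges of a $k$-edge-connected hypergraph on $U$.*

We also need a standard consequence of Theorem 8.

**Lemma 13** ($\star$). *Let $W$ be an $11q$-connected graph, and let a set of at most $q$ of its vertices be partitioned into classes. Then the classes extend to pairwise disjoint connected sets in $W$.*

## 3 From Random Samples to Almost Dominating Sets

We apply the results of this section both to graphs and to incidence graphs of hypergraphs. To cover both cases, let $\Gamma$ be a graph with an independent set of *free* vertices, possibly empty. A *$p$-sample* contains every free vertex, and contains each other vertex independently with probability $p$. Its *components* are those of the subgraph it induces.

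A *charged partition* is a partition of $V(\Gamma)$ in which every edge between different parts is charged to one of its ends. An edge with a free end must be charged to that end. Let $\operatorname{ch}(v)$ be the number of edges charged to $v$.

Order all vertex sets by size, breaking ties in a fixed way. For a sample $S$, let $M_S(v)$ be the largest component of $S$ that dominates $v$, or $\emptyset$ if there is none. Vertices with the same nonempty value of $M_S$ form a *cell*. Each remaining vertex is a cell by itself.

**Lemma 14.** *The cells of a $p$-sample can be made into a charged partition with $\mathbb E[\operatorname{ch}(v)]\le1/p$ for every vertex $v$.*

*Proof.* Say that a neighbour $u$ of $v$ is *above* $v$ in $S$ if $M_S(u)>M_S(v)$ or $M_S(u)=M_S(v)=\emptyset$. Such a neighbour is not in $S$, since otherwise $M_S(u)$ would contain $u$ and dominate $v$. Every edge between two cells has one end above the other, and we charge it to the other end. Free vertices lie in $S$, so this respects the charging rule.

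Fix $v$ and $S$. We claim that at most one non-free vertex $u\in S\cap N(v)$ is above $v$ in $S-u$. Suppose that $u$ and $u'$ are two such vertices, and put $D=M_{S-u}(u)$ and $D'=M_{S-u'}(u')$. The set $D'$ does not dominate $v$, so $u\notin D'$. Hence $D'\cup\{u'\}$ is a connected subset of $S-u$ that dominates $v$, and
$$|D|\ge|M_{S-u}(v)|\ge|D'|+1.$$
By symmetry $|D'|\ge|D|+1$, a contradiction.

For a non-free neighbour $u$, let $q_u$ be the probability that $u$ is above $v$ in $S-u$. This event is independent of whether $u\in S$, so the claim gives $\sum_u pq_u\le1$. Therefore $\mathbb E[\operatorname{ch}(v)]\le\sum_u(1-p)q_u\le1/p$. ∎

Now give the vertices nonnegative weights $a_v$ with sum $1$. For a sample of $\Gamma[P]$, its *best component* is one that dominates the greatest weight in $P$. Ties are broken in a fixed way, and the best component of an empty sample is empty. Call $P$ *$p$-good* if the best component of a $p$-sample of $\Gamma[P]$ leaves expected weight at most $\theta a(P)$ undominated in $P$.

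**Lemma 15.** *For every $\Delta>0$ there is a charged partition with $\sum_v a_v\operatorname{ch}(v)\le\Delta$ that has the following property. Let $P$ be a part of positive weight in which no non-free vertex weighs more than $a(P)/2$, and let $s$ be the scale of $a(P)$. Then $P$ is $p$-good whenever $(s+2)^2/(\theta\Delta)\le p\le1$.*

*Proof.* Write $s(P)$ for the scale of $a(P)$. Choose a charged partition minimizing
$$\sum_v a_v\operatorname{ch}(v)+\Delta\sum_{P:\,a(P)>0}\frac{a(P)}{s(P)+1}.$$
The partition with one part has value $\Delta$, which gives the first assertion.

Split a part $P$ into the cells of a $p$-sample of $\Gamma[P]$, and charge the new edges by Lemma 14. The first term grows by at most $a(P)/p$ in expectation. Let $w$ be the total weight of the cells that weigh at most $a(P)/2$. Those of positive weight have scale at least $s+1$, so the second term drops by at least $\Delta w/(s+2)^2$. By minimality,
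$$\mathbb E[w]\le\frac{(s+2)^2a(P)}{p\Delta}\le\theta a(P).$$
At most one cell weighs more than $a(P)/2$. By assumption it is not a single undominated vertex, so a component dominates it. The best component therefore leaves weight at most $w$ undominated. ∎

## 4 From Almost Dominating Sets to Dense Minors

We now distribute vertices among the almost dominating sets. In the next lemma, $B_i$ stands for the vertices that the $i$-th set does not dominate and hence cannot receive.

**Lemma 16.** *Let $L\ge2$, and let $A$ be a graph with $y\ge1$ vertices and total volume $\nu\ge10^7Ly$. Let $B_1,\dots,B_L$ be vertex sets of volume at most $\nu/1000$. Then there are a set $I\subseteq[L]$ with $|I|\ge L/2$ and disjoint sets $X_i\subseteq V(A)\setminus B_i$, $i\in I$, such that at most $2L^2\exp(-\nu/(5L^2))$ ordered pairs of distinct indices give non-adjacent sets.*

*Proof.* Put $\mu=\nu/L$. Add fewer than $L$ isolated vertices, placing them in every $B_i$, so that $L$ divides the number of vertices. Sort the vertices by nonincreasing degree and cut the sequence into *blocks* of size $L$. Since $y\ge L$, there are at most $2y/L$ blocks.

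Let $d_b$ be the least degree in block $b$. All degrees in block $b+1$ are at most $d_b$, and the first block has volume at most $Ly$. Hence
$$\mu-y\le\sum_b d_b\le\mu.$$

Order each block uniformly and independently at random. Let $R_i$ consist of the $i$-th vertex of every block, and put $X_i=R_i\setminus B_i$.

Call a vertex *$i$-rich* if at least half of its neighbours lie outside $B_i$. Let $U_{i,b}$ be the set of $i$-rich vertices of block $b$ with no neighbour in $X_i$. By independence of the blocks, each $i$-rich vertex of block $b$ lies in $U_{i,b}$ with probability at most $e^{-d_b/(2L)}$. Call the block *$i$-bad* if $|U_{i,b}|>100Le^{-d_b/(2L)}$. This has probability at most $1/100$.

Let $I$ be the set of indices $i$ satisfying the following conditions:

1. The sum of $d_b$ over the $i$-bad blocks is at most $\mu/8$.
2. $\operatorname{vol}(R_i\cap B_i)\le\mu/8$.
3. $\sum_u\bigl||N(u)\cap R_i|-\deg(u)/L\bigr|\le\mu/32$.

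The first two quantities have expectations at most $\mu/100$ and $\mu/1000$. The variable $|N(u)\cap R_i|$ is a sum of independent indicators with mean $\deg(u)/L$. So the third quantity has expectation at most
$$\sum_u\sqrt{\deg(u)/L}\le\sqrt{y\mu}\le\mu/3000.$$
Markov's inequality gives $\Pr[i\notin I]\le1/10$.

Let $j\in I$ and $i\ne j$. By condition 3, the vertices of $R_j$ that are not $i$-rich have volume at most
$$2\sum_{u\in B_i}|N(u)\cap R_j|\le2\left(\frac{\mu}{1000}+\frac{\mu}{32}\right)\le\frac\mu8.$$
Suppose also that $i\in I$ and that $X_i,X_j$ are not adjacent. Consider the blocks that are not $i$-bad and whose vertex in $R_j$ is $i$-rich and outside $B_j$. Their values $d_b$ sum to at least $\mu-y-3\mu/8\ge\mu/2$. In each of them, the vertex of $R_j$ lies in $U_{i,b}$.

Condition on $R_i$. In a block that is not $i$-bad, the vertex of $R_j$ lies in $U_{i,b}$ with probability at most $200e^{-d_b/(2L)}$, independently of the other blocks. A union bound over sets of blocks gives
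$$\Pr[i,j\in I\text{ and }X_i,X_j\text{ are not adjacent}]\le201^{2y/L}e^{-\mu/(4L)}\le e^{-\nu/(5L^2)}.$$
By Markov's inequality, the bound on non-adjacent pairs fails with probability at most $1/2$, and $|I|<L/2$ has probability at most $1/5$. ∎

Besides a dense minor, each part must supply a highly connected subgraph through which its branch sets can be reached. We call this subgraph a *switch*.

**Lemma 17.** *Let $\ell$ be a positive integer, and let $G'$ have minimum degree at least $d\ge10^9\ell$, no free vertices, and weights proportional to degrees. Let $P$ be a nonempty vertex set with at most $\theta\operatorname{vol}(P)$ edges leaving it. Suppose that $P$ is $p$-good for some $p\le\theta/(16\ell)$. Then $G'[P]$ contains a $\lfloor d/30\rfloor$-connected subgraph $W$ and $3\ell$ disjoint connected sets avoiding $W$ such that:*

1. *the sets have distinct neighbours in $W$, called their anchors;*
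2. *the fraction of pairs of these sets that are non-adjacent is at most $\exp(-\operatorname{vol}(P)/(5000\ell^2))$.*

*Proof.* Put $L=8\ell$ and $\omega=\operatorname{vol}(P)\ge d|P|$. The graph $G'[P]$ has average degree at least $d/2$, so $|P|\ge d/2$ and $\omega\ge d^2/2$.

Let each vertex of $P$ independently join at most one of $2L$ samples, each with probability $p$. The best component of a sample leaves volume more than $8\theta\omega$ undominated with probability at most $1/8$. Also, the expected volume of all sampled vertices is at most $\theta\omega$. By Markov's inequality, we may fix an outcome with both of the following properties:

- The sampled vertices have volume at most $4\theta\omega$.
- The samples contain disjoint connected sets $D_1,\dots,D_L$ whose undominated sets $B_i\subseteq P$ have volume at most $8\theta\omega$.

Delete from $G'[P]$ the sampled vertices and the vertices lying in more than $\ell$ of the sets $B_i$. The latter have volume at most $64\theta\omega$. The remaining graph $H$ has $m\ge\omega/3$ edges.

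Split $V(H)$ uniformly at random into two sets. The number of edges inside either set has mean $m/4$ and variance at most
$$\sum_v\deg_H(v)^2\le2m|P|\le6m^2/d.$$
By Chebyshev's inequality, $H$ has disjoint induced subgraphs $A,A'$ with at least $m/5\ge\omega/15$ edges each. Theorem 7 gives the switch $W$ inside $A'$.

The graph $A$ has total volume $\nu\ge2\omega/15\ge10^7L|V(A)|$. In $A$, each set $B_i\cap V(A)$ has volume at most $60\theta\nu$. Apply Lemma 16. Since $D_i$ dominates $X_i$, the sets $D_i\cup X_i$ with $i\in I$ are connected.

Every vertex of $W$ is adjacent to all but at most $\ell$ of the sets $D_i$, and $|I|\ge4\ell$. We can thus greedily give distinct anchors to $3\ell$ of the sets $D_i\cup X_i$. These sets form at least $6\ell^2$ ordered pairs, so their non-adjacent fraction is at most $22\exp(-\omega/(2400\ell^2))$. As $\omega\ge d^2/2$, this is at most the claimed bound. ∎

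## 5 From Edge Connectivity to Shared Terminals

In this section, each terminal of a hypergraph stands for one of the parts above. A light part can serve only a small share of the branch sets. To specify this share, let $T=2^\tau$ and define, for $0<x\le1$,
$$\lambda(x)=\max\left\{0,\left\lfloor\tfrac18\lg\tfrac1x\right\rfloor-3\right\},\qquad\ell(x)=2^{-\lambda(x)}T.$$
Then
$$\ell(x)\le16x^{1/8}T,\qquad\text{and}\qquad\lambda(x)\ge j\ge1\ \text{ implies }\ x\le2^{-8j-24}.\tag{1}$$

**Proposition 18.** *There is an absolute integer $\Lambda$ such that the following holds for all large integers $\tau$. Let $\mathcal H$ be a $\Lambda T$-edge-connected hypergraph whose terminals have weights $a_v\ge T^{-1/10}$ with sum $1$. Then there are a set of row colours and a set of column colours, each of size between $T/2$ and $T$, edge-disjoint connected subhypergraphs $\mathcal C_x$ indexed by the colours, and lists $\mathcal L(v)$ of colours such that:*

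1. *$|\mathcal L(v)|\le2\ell(a_v)$, and $v$ belongs to $\mathcal C_x$ whenever $x\in\mathcal L(v)$;*
2. *for every row colour $x$ and column colour $y$,*
$$\sum_{v:\ x,y\in\mathcal L(v)}\frac{a_v}{\ell(a_v)^2}\ge\frac1{4T^2}.$$

**Intuition of the construction.** We merge terminals into larger and larger *territories*. At each merge we set aside random edge sets that join the merged territories. Light territories serve few colours, so the total loss of connectivity is a convergent sum. For this we must bound the number of rounds at each scale, even when the terminal weights are very uneven. Lemmas 19 and 20 make this possible. Finally, random labels decide which colours each territory serves.

Call a nonempty set $S$ of terminals *balanced* if all its members have positive weight and none weighs more than $\frac67a(S)$.

**Lemma 19.** *Let a $k$-edge-connected hypergraph, $k>0$, have nonnegative edge costs with sum $\gamma$. Let its terminals have nonnegative weights with sum $w>0$, none exceeding $2w/3$. Then some balanced set $S$ lies in a connected subhypergraph of cost at most $30\gamma a(S)/(kw)$.*

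*Proof.* The case $\gamma=0$ is immediate. Otherwise put $\varepsilon=5\gamma/(kw)$ and $\rho_v=\varepsilon a_v$. Suppose that no balanced set $S$ can be connected at cost at most $6\varepsilon a(S)$.

A path is a sequence of distinct edges in which consecutive edges intersect, and its length is its total cost. We process the terminals of positive weight from lightest to heaviest, maintaining residual costs that start at the given costs. When $v$ is processed, let $f_v(x)$ be the minimum of $\rho_v$ and the residual distance from $v$ to $x$. Then subtract
$$g_v(e)=\max_{x\in e}f_v(x)-\min_{x\in e}f_v(x)$$
from the residual cost of each edge $e$. Residual costs stay nonnegative by the triangle inequality, so $\sum_{v,e}g_v(e)\le\gamma$. Say that $v$ *touches* $e$ if $g_v(e)>0$.

We prove by induction that if $f_v(x)<\rho_v$, then the original distance from $v$ to $x$ is at most $2\rho_v$. Assume $x\ne v$, and take a path $e_1,\dots,e_m$ from $v$ to $x$ of residual length less than $\rho_v$. Form an auxiliary graph on these edges, joining two of them if they intersect or are touched by a common earlier terminal. Let $Q$ be a shortest $e_1$–$e_m$ path in this graph, and let $S'$ be the set of earlier terminals that touch an edge of $Q$.

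Since $Q$ is induced, each $u\in S'$ touches at most two of its edges. It has reduced the cost of each by at most $\rho_u$. By induction, it is joined to each by a path of original length at most $2\rho_u$. These paths and $Q$ form a connected subhypergraph containing $v$, $x$ and $S'$, whose original cost is at most
$$\rho_v+6\sum_{u\in S'}\rho_u\le6\varepsilon a(S'\cup\{v\}).$$
Hence $S'\cup\{v\}$ is not balanced. As $v$ is its heaviest member, $a(S')<a_v/6$. The displayed cost is then at most $2\rho_v$, completing the induction.

Call $v$ *short* if $f_v<\rho_v$ everywhere. If there is a short terminal, let $v$ be the first one, and let $S$ consist of $v$ and all later terminals. This set can be connected at cost at most $2\rho_v|S|\le2\varepsilon a(S)$. It is therefore not balanced, and $a(S)\le\frac76\cdot\frac23w=\frac79w$.

So the processed terminals that are not short weigh at least $2w/9$. For such a terminal $v$, every threshold $z\in(0,\rho_v]$ defines a cut with side $\{f_v<z\}$. Integrating over $z$ gives $\sum_eg_v(e)\ge k\rho_v$. Thus $\gamma\ge2k\varepsilon w/9=10\gamma/9$, a contradiction. ∎

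**Lemma 20.** *Let $k\ge4r^2$ be an integer. Let a $k$-edge-connected hypergraph have $r$ terminals with nonnegative weights of sum $1$, none exceeding $1/2$. Then there are edge-disjoint connected subhypergraphs $F_i$, each with at most $r$ edges, and balanced sets $S_i\subseteq V(F_i)$, such that each terminal lies in at most $k$ sets $S_i$ and $\sum_ia(S_i)\ge k/1000$.*

*Proof.* For every cut $X$, fix a set $E_X$ of $k$ edges crossing it. We choose the pairs $(F_i,S_i)$ one at a time. Let $u_X$ be the number of edges of $E_X$ used so far, and put $\sigma=\sum_ia(S_i)$. We maintain
$$\Phi:=\sum_Xe^{u_X/r}\le2^re^{160\sigma/r}.$$

Suppose $\sigma<k/1000$. Then $u_X\le r^2+160\sigma\le k/2$, so the unused edges form a $k/2$-edge-connected hypergraph. Give weight zero to the terminals that already lie in $k$ sets. They weighed at most $\sigma/k$ in total, so weight at least $3/4$ remains.

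Give an unused edge $e$ the cost $\sum_{X:\,e\in E_X}e^{u_X/r}$. The total cost is at most $k\Phi$. Lemma 19 yields a balanced set $S$ inside a connected subhypergraph $F$ of cost at most $80\Phi a(S)$. After deleting redundant edges, $F$ has at most $r$ edges.

Since $e^z-1\le2z$ on $[0,1]$, adding $(F,S)$ increases $\Phi$ by at most $160\Phi a(S)/r$. This preserves the invariant. Every step uses an edge, so the process ends with $\sigma\ge k/1000$. ∎

We now construct the territories for Proposition 18. Let $r\le T^{1/10}$ be the number of terminals, and set
$$k=\frac{\Lambda T}2,\quad\Delta=\frac k{14000},\quad p_s=\frac{(s+2)^2}{\theta\Delta},\quad h_s=s+40,\quad\alpha_s=32\cdot2^{-s/8}Th_sp_s.$$
Since $\alpha_s=O(2^{-s/8}(s+2)^3/\Lambda)$, we can fix $\Lambda$ so that
$$\sum_{s\ge0}10^5(s+2)^2\alpha_s\le\tfrac14.\tag{2}$$
Only scales $s\le\tau/10$ occur below, and for these $p_s\le1$ when $\tau$ is large.

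**Description of the construction.** The current territories partition the terminals, and each has a terminal as its *representative*. Initially they are singletons. While every territory weighs at most $1/2$, we perform the following round.

**Step 1.** Move the weight of each territory onto its representative. Apply Lemma 20, with parameter $k$, to the hypergraph of remaining edges.

**Step 2.** Form a bipartite graph $\Gamma$ whose free vertices are the representatives. Its other vertices are the subhypergraphs $F_i$, each of weight zero and adjacent to the members of $S_i$. Apply Lemma 15 to $\Gamma$ with parameter $\Delta$.

**Step 3.** For a part $P$ whose weight has scale $s$, let $P^\circ$ be the set of representatives that lie in the best component of a $p_s$-sample of $\Gamma[P]$ with probability at least $3/4$. Write $\operatorname{ex}(S)=a(S)-\max_{v\in S}a_v$, with $\operatorname{ex}(\emptyset)=0$. Choose a scale $s$, called the scale of the round, such that
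$$\sum_{P\text{ of scale }s}\operatorname{ex}(P^\circ)\ge\frac{6\cdot10^{-5}}{(s+1)(s+2)}.\tag{3}$$

**Step 4.** For each part $P$ of scale $s$ with $|P^\circ|\ge2$, merge the territories represented in $P^\circ$ into a territory $N$. They are the *children* of $N$. Any one of their representatives becomes the representative of $N$.

**Step 5.** For each new territory $N$, let every $F_i$ in its part independently choose at most one of $2\ell(a(N))$ indices, each with probability $h_sp_s$. Each index defines an $h_sp_s$-sample of $\Gamma[P]$. Take the component of this sample containing the representative of $N$. That representative and the subhypergraphs $F_i$ in the component form a connected subhypergraph, called a *bundle* of $N$. Remove the edges of every $F_i$ that chose an index.

The *loss* of a bundle of $N$ is the total weight of the children whose representatives it does not contain. The loss of $N$ is the average loss of its bundles.

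**Lemma 21.** *The random choices can be fixed so that every round can be performed, the construction ends with a territory of weight more than $1/2$, and the losses of all merged territories sum to at most $2^{-12}$.*

*Proof.* Consider a round in which the remaining hypergraph is $k$-edge-connected, so that Step 1 applies.

*A scale satisfying (3) exists.* Let $P(i)$ be the part containing $F_i$. Edges between parts are charged to representatives, so $\sum_ia(S_i\setminus P(i))\le\Delta$. As each $S_i$ is balanced,
$$\sum_i\operatorname{ex}(S_i\cap P(i))\ge\frac17\sum_ia(S_i)-\Delta\ge\frac k{14000}.$$
If $v_P$ is a heaviest vertex of $P$, then $\operatorname{ex}(S_i\cap P)\le a((S_i\cap P)\setminus\{v_P\})$. Each representative lies in at most $k$ sets $S_i$, so $\sum_P\operatorname{ex}(P)\ge1/14000$.

A free vertex dominated by a component belongs to it. Since a part $P$ of scale $s$ is $p_s$-good, we have $a(P\setminus P^\circ)\le4\theta a(P)$. Therefore
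$$\sum_P\operatorname{ex}(P^\circ)\ge\frac1{14000}-4\theta\ge6\cdot10^{-5}.$$
The numbers $1/((s+1)(s+2))$ sum to $1$, which gives (3). In particular each round performs a merge, so there are fewer than $r$ rounds.

*Few rounds have scale $s$.* Consider
$$\Psi_s=\sum_Na(N)\min\{1,2^sa(N)\},$$
summed over the current territories. It never decreases and is at most $1$. A territory created in a round of scale $s$ has weight between $2^{-s-2}$ and $2^{-s}$. Its creation increases $\Psi_s$ by
$$2^s\Bigl(a(P^\circ)^2-\sum_{v\in P^\circ}a_v^2\Bigr)\ge2^sa(P^\circ)\operatorname{ex}(P^\circ)\ge\tfrac14\operatorname{ex}(P^\circ).$$
By (3), at most $10^5(s+2)^2$ rounds have scale $s$.

*The random choices.* By (1), each $F_i$ chooses an index with probability at most $\alpha_s\le1$. Before the first round, fix $2k$ crossing edges for every cut. Each $F_i$ contains at most $r$ of the fixed edges of a cut, so the squares of these numbers sum to at most $2kr$. By Hoeffding's inequality, a round removes more than $2k\alpha_s+2r\sqrt k$ of them with probability at most $e^{-4r}$. The probability that this happens for some cut is less than $1/2$.

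Two members of $P^\circ$ lie in one component of a $p_s$-sample with probability at least $1/2$. An $h_sp_s$-sample stochastically dominates the union of $h_s$ independent $p_s$-samples. So a bundle misses a given child's representative with probability at most $2^{-h_s}$. With probability at least $1/2$, the losses of the new territories sum to at most $2^{1-h_s}$. Fix an outcome satisfying both this bound and the bounds for all cuts.

By (2), all rounds together remove at most $k/2+2r^2\sqrt k\le k$ of the fixed edges of any cut. Thus the remaining hypergraph stays $k$-edge-connected, and the construction continues until it ends. The total loss is at most
$$\sum_{s\ge0}10^5(s+2)^22^{-s-39}\le2^{-12}.\qquad\blacksquare$$

All bundles are pairwise edge-disjoint. It remains to assign them to colours.

*Proof of Proposition 18.* Let $N^*$ be the final territory of weight more than $1/2$. The territories contained in $N^*$, including the initial singletons, form a rooted tree. From now on we consider only these territories, and $a_v$ again denotes the original weight of $v$.

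A colour consists of a side, row or column, and a string in $\{0,1\}^\tau$. Index the bundles of a merged territory $N$ by a side and a string of length $\tau-\lambda(a(N))$. The bundle of a colour $x$ at $N$ is the one indexed by the side of $x$ and the final bits of its string.

Say that $x$ *loses* a terminal $v\in N^*$ if, at some merged territory containing $v$, the bundle of $x$ misses the representative of the child containing $v$. Let $B_x$ be the set of terminals that $x$ loses. Every bundle of a given territory corresponds to equally many colours. By Lemma 21, the average of $a(B_x)$ over all $2T$ colours is at most $2^{-12}$.

Next, give each territory $N$ a row label and a column label, both binary strings of length $\lambda(a(N))$. The labels of $N^*$ are empty. A child extends the labels of its parent by independent uniform bits. A colour is *admitted* at $N$ if its string begins with the label of $N$ for its side. Exactly $2\ell(a(N))$ colours are admitted at $N$, and they are admitted at all ancestors of $N$. If $N$ is merged, they have distinct bundles there.

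Take the union of the bundles of $x$ at the territories that admit it. Let $\mathcal C_x$ be the component containing the representative of $N^*$, or that terminal alone if $N^*$ is a singleton. These subhypergraphs are edge-disjoint.

For $v\in N^*$, let $\mathcal L(v)$ consist of the colours that are admitted at $\{v\}$ and do not lose $v$. All other lists are empty. Following the bundles from $N^*$ down to $\{v\}$ proves assertion 1.

For assertion 2, let $B\subseteq N^*$ be fixed independently of the labels. For a row colour $x$ and a column colour $y$, define
$$Z_B(x,y)=\sum_{\substack{v\in B\\ x,y\text{ admitted at }\{v\}}}a_v4^{\lambda(a_v)},\qquad\operatorname{dev}(B)=\max_{x,y}|Z_B(x,y)-a(B)|.$$
We claim that $\mathbb E[\operatorname{dev}(B)]\le2^{-12}$.

Define $Z^j$ like $Z_B$, but truncate the labels of each $\{v\}$ to length $\min\{j,\lambda(a_v)\}$ and use that length in the exponent. Then $Z^0=a(B)$ and $Z^\tau=Z_B$. Let $\mathcal N_j$ be the family of maximal territories with $\lambda(a(N))\ge j$. For fixed $x,y$,
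$$Z^j-Z^{j-1}=4^{j-1}\sum_{N\in\mathcal N_j}a(B\cap N)\,\chi_N(4\xi_N-1).$$
Here $\chi_N$ indicates that both labels of $N$ match in the first $j-1$ positions, and $\xi_N$ indicates that both match in position $j$. The variables $\xi_N$ have mean $1/4$. They are mutually independent and independent of all earlier positions. Since the territories in $\mathcal N_j$ are disjoint, (1) gives
$$\mathbb E[(Z^j-Z^{j-1})^2]\le16^j\sum_{N\in\mathcal N_j}a(N)^2\le2^{-4j-24}.$$
The difference depends only on the first $j$ bits of $x$ and $y$. Summing over these $4^j$ choices and taking square roots yields
$$\mathbb E\Bigl[\max_{x,y}|Z^j-Z^{j-1}|\Bigr]\le2^{-j-12}.$$
Summing over $j\ge1$ proves the claim.

The sets $B_x$ do not depend on the labels. We can therefore fix labels for which
$$\operatorname{dev}(N^*)+\frac1{2T}\sum_x\bigl(a(B_x)+\operatorname{dev}(B_x)\bigr)\le3\cdot2^{-12}<\frac1{1000}.$$
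Discard the colours with $a(B_x)+\operatorname{dev}(B_x)>1/10$. There are at most $T/50$ of them. For every remaining row colour $x$ and column colour $y$,
$$\sum_{v:\ x,y\in\mathcal L(v)}a_v4^{\lambda(a_v)}\ge Z_{N^*}(x,y)-Z_{B_x}(x,y)-Z_{B_y}(x,y)\ge\frac12-\frac1{1000}-\frac15>\frac14.$$
Dividing by $T^2$ gives assertion 2. ∎

## 6 From Dense Minors to a Complete Minor

We first separate the vertices used for the dense minors from those used to connect them.

**Lemma 22** ($\star$). *For every positive integer $D$ there is $C$ such that the following holds for all large $t$. Every $Ct$-connected graph $G$ with at least $Ct^2\log t$ edges and no $K_t$ minor has disjoint vertex sets $Y,Z$ such that:*

1. *$|Y|\le t\log^6t$, and $G[Y]$ has at least $Dt^2\log t$ edges;*
2. *every vertex of $Y$ has at least $Dt$ neighbours in each of $Y$ and $Z$;*
3. *after deleting fewer than $Dt$ vertices from $G-Y$, all remaining vertices of $Z$ lie in one component.*

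*Proof of Theorem 3.* For bounded $t$, the theorem follows from [13, 21] by enlarging $C$. So let $t$ be large, and suppose that $G$ satisfies the hypotheses but has no $K_t$ minor. Let $T$ be a power of two with $2t\le T<4t$. Choose an absolute integer $D$ that is large in terms of $\Lambda$ and $\theta$, and take $C$, $Y$ and $Z$ from Lemma 22. Put $G'=G[Y]$ and $d=Dt$. Volumes refer to $G'$.

*The parts.* Apply Lemma 15 to $G'$ with no free vertices, weights $\deg(v)/\operatorname{vol}(Y)$ and $\Delta=\theta d/4$. Each weight is at least $d/\operatorname{vol}(Y)$, so at most $\theta\operatorname{vol}(Y)/4$ edges join different parts. Keep the parts $P$ with at most $\theta\operatorname{vol}(P)$ edges leaving them. Their total volume $V^*$ satisfies
$$V^*\ge\operatorname{vol}(Y)/2\ge Dt^2\log t.$$

For a kept part, put $a_P=\operatorname{vol}(P)/V^*$ and $\ell_P=\ell(a_P)$. As in Lemma 17, $\operatorname{vol}(P)\ge d^2/2$. Since $V^*\le t^2\log^{12}t$, we have $a_P\ge T^{-1/10}$.

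Every vertex of $P$ has degree at most $|P|+\theta\operatorname{vol}(P)<\operatorname{vol}(P)/2$. So $P$ is $p$-good for $p=4(s+2)^2/(\theta^2d)$, where $s$ is the scale of $\operatorname{vol}(P)/\operatorname{vol}(Y)$. We have $a_P\le2^{1-s}$, so (1) gives $\ell_P\le32\cdot2^{-s/8}T$. For large $D$, it follows that $p\le\theta/(16\ell_P)$ and $d\ge10^9\ell_P$.

Lemma 17 now provides a switch $W_P$ and $3\ell_P$ anchored connected sets in $P$. Choose $\Lambda T$ vertices of $W_P$ that are not anchors, and call them *ports*.

*The hypergraph.* Take the subgraph of $G$ induced by $V(G)\setminus Y$ and all ports. For every kept part, add a new terminal adjacent to its ports. After deleting fewer than $\Lambda T$ non-terminals, each terminal still has a port, and this port still has a neighbour in $Z$. By Lemma 22, all terminals then lie in one component.

Theorem 12 gives a $\Lambda T$-edge-connected hypergraph on the kept parts. Its edges are represented by disjoint connected sets of $G$ that meet $Y$ only in ports. An edge contains the terminal $P$ exactly when its set contains a port of $W_P$. Apply Proposition 18 with the weights $a_P$.

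*The branch sets.* Independently in each kept part $P$, assign distinct anchored sets to the colours of $\mathcal L(P)$, uniformly at random. Give each assigned anchor the colour of its set. Give a port colour $x$ if it lies in a set representing an edge of $\mathcal C_x$.

In each switch, partition the ports and anchors by colour, with uncoloured vertices as singleton classes. There are at most $(\Lambda+3)T$ such vertices, and $\lfloor d/30\rfloor\ge11(\Lambda+3)T$. Lemma 13 extends the classes to disjoint connected sets in the switch.

Let $G_x$ be the union of the sets representing the edges of $\mathcal C_x$, the sets of colour $x$ in the switches, and the anchored sets assigned to $x$. The sets $G_x$ are pairwise disjoint. Each is connected, because $\mathcal C_x$ is connected and contains every terminal whose list contains $x$.

For a row colour $x$ and a column colour $y$, Lemma 17 and Proposition 18 give
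$$\Pr[G_x,G_y\text{ are not adjacent}]\le\exp\Biggl(-\frac{V^*}{5000}\sum_{P:\ x,y\in\mathcal L(P)}\frac{a_P}{\ell_P^2}\Biggr)\le\exp\left(-\frac{V^*}{20000T^2}\right).$$
This is less than $T^{-2}$ for large $D$. There are at most $T^2$ such pairs, so some outcome makes every row set adjacent to every column set. Hence $G$ has a $K_{t,t}$ minor. Contracting a perfect matching of it gives a $K_t$ minor, a contradiction. ∎

## 7 Conclusion

Almost dominating connected sets allow vertices to be distributed nearly as freely as CDSs do, and they are available at linear connectivity once the graph is cut into suitable parts. This determines, up to a constant factor, how many edges and vertices a $Ct$-connected graph with no $K_t$ minor can have.

Our constant $C$ is much larger than the $31/2$ of Böhme et al. It would be interesting to know whether $O(t\log t)$ vertices already force a $K_t$ minor at their connectivity, or even at connectivity $(1+\varepsilon)t$. Another open problem is to determine the best leading constant in Corollary 4 when $k/t$ tends to infinity.

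## References

1. T. Böhme, K. Kawarabayashi, J. Maharry and B. Mohar. Linear connectivity forces large complete bipartite minors. *J. Combin. Theory Ser. B* 99, 2009.
2. K. Censor-Hillel, M. Ghaffari, G. Giakkoupis, B. Haeupler and F. Kuhn. Tight bounds on vertex connectivity under sampling. *ACM Trans. Algorithms* 13, 2017.
3. K. Censor-Hillel, M. Ghaffari and F. Kuhn. A new perspective on vertex connectivity. *SODA*, 2014.
4. J. Cheriyan and M. R. Salavatipour. Packing element-disjoint Steiner trees. *ACM Trans. Algorithms* 3, 2007.
5. M. Christoph, Z. Hunter and B. Sudakov. Thinning and sprinkling: from robust sampling to almost Hamiltonicity. arXiv:2609.30165, 2026.
6. M. Delcourt and L. Postle. Reducing linear Hadwiger's conjecture to coloring small graphs. *J. Amer. Math. Soc.* 38, 2025.
7. H. R. Hind and O. Oellermann. Menger-type results for three or more vertices. *Congr. Numer.* 113, 1996.
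8. J. Holm, V. King, M. Thorup, O. Zamir and U. Zwick. Random $k$-out subgraph leaves only $O(n/k)$ inter-component edges. *FOCS*, 2019.
9. D. R. Karger, P. N. Klein and R. E. Tarjan. A randomized linear-time algorithm to find minimum spanning trees. *J. ACM* 42, 1995.
10. P. N. Klein and R. Ravi. A nearly best-possible approximation algorithm for node-weighted Steiner trees. *J. Algorithms* 19, 1995.
11. J. Komlós and E. Szemerédi. Topological cliques in graphs. *Combin. Probab. Comput.* 3, 1994.
12. J. Könemann, S. Sadeghian and L. Sanità. An LMP $O(\log n)$-approximation algorithm for node weighted prize collecting Steiner tree. *FOCS*, 2013.
13. A. V. Kostochka. Lower bound of the Hadwiger number of graphs by their average degree. *Combinatorica* 4, 1984.
14. X. Lin. An asymptotically tight $t\log t$ bound for $k$-connected subgraphs in dense $K_t$-minor-free graphs. arXiv:2607.21222, 2026.
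15. W. Mader. Existenz $n$-fach zusammenhängender Teilgraphen in Graphen genügend großer Kantendichte. *Abh. Math. Sem. Univ. Hamburg* 37, 1972.
16. A. Niklanovits, K. Simonov, S. Verma and Z. Zeif. Connected partitions via connected dominating sets. arXiv preprint, March 2025.
17. S. Norin and L. Postle. Connectivity and choosability of graphs with no $K_t$ minor. *J. Combin. Theory Ser. B* 158, 2023. arXiv:2004.10367.
18. S. Norin, L. Postle and Z.-X. Song. Breaking the degeneracy barrier for coloring graphs with no $K_t$ minor. *Adv. Math.* 422, 2023. arXiv:1910.09378.
19. S. A. Plotkin, D. B. Shmoys and É. Tardos. Fast approximation algorithms for fractional packing and covering problems. *Math. Oper. Res.* 20, 1995.
20. R. Thomas and P. Wollan. An improved linear edge bound for graph linkages. *European J. Combin.* 26, 2005.
21. A. Thomason. An extremal function for contractions of graphs. *Math. Proc. Cambridge Philos. Soc.* 95, 1984.

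## A Missing Proofs from Sections 2 and 6

*Proof of Lemma 13.* Let $Q$ be the given vertex set. The minimum degree is at least $11q$, so we can give each vertex of $Q$ a first and a second neighbour outside $Q$, all distinct. Order each class, and pair the second neighbour of each vertex with the first neighbour of its successor. The graph $W-Q$ is $10q$-connected, so Theorem 8 joins these pairs by disjoint paths. Each class together with its paths is connected, and these sets are pairwise disjoint. ∎

*Proof of Lemma 22.* Let $k=D't$, where the integer $D'$ is large in terms of $D$ and $c_0$. Take $C$ large in terms of $D'$ and $C_0$, and let $n=|V(G)|$.

We first find at most $\lceil\log t\rceil$ disjoint $k$-connected subgraphs $H_i$ whose combined vertex set $X$ has at most $t\log^6t$ vertices and spans at least $8Dt^2\log t$ edges. If $n\le t\log^6t$, take $H_1=G$.

Otherwise, choose $\lceil\log t\rceil$ subgraphs one at a time using Theorem 9. At each step, the set $X$ of vertices already chosen has size $O(t\log^4t)$. By Theorem 10, at most $2tn$ edges leave $X$ when $t$ is large. Since $G$ has minimum degree at least $Ct$, the graph $G-X$ has at least $(C/4-1)tn\ge C_0kn$ edges. So the next subgraph exists. Each subgraph has at least $k^2/2$ edges, which gives the required total.

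Now place each vertex of $X$ in $Y$ or $Z$, uniformly and independently. The expected fraction of the edges of $G[X]$ that lie in $G[Y]$ is $1/4$. With probability at least $1/7$, this fraction is at least $1/8$, giving assertion 1.

With probability $1-o(1)$, each vertex of $X$ has at least $k/4$ neighbours in both $Y$ and $Z$, by Chernoff's inequality. This gives assertion 2. Also with probability $1-o(1)$, every graph $H_i-Y$ is $c_0k$-connected, by Theorem 11.

For each partition of the subgraphs $H_i$ into two nonempty families, Menger's theorem gives $k$ disjoint paths between the families with no internal vertex in $X$. Each path has both ends in $Z$ with probability $1/4$, independently of the others. There are at most $2t$ such partitions. So with probability $1-o(1)$, at least $k/8$ paths avoid $Y$ for each of them.

Fix an outcome with all these properties, and delete fewer than $Dt$ vertices from $G-Y$. Each $H_i-Y$ remains nonempty and connected. For every partition of these subgraphs into two families, a path between the families survives. All remaining vertices of $Z$ therefore lie in one component, which is assertion 3. ∎
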